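# Diffusion and the Kubo formula at arbitrary disorder for Anderson models with a Cauchy component

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for the disorder-averaged position of a quantum particle in a static random potential on $\mathbb Z^d$. It holds in every dimension, at all energies and at every strength of the disorder, provided that the potential contains an independent Cauchy component, however small. All moments converge. The limiting covariance, which may vanish, determines the dc conductivity through the Einstein relation, and the spectrum is purely absolutely continuous wherever the covariance is nonzero. The proofs rest on an exact Itô isometry for the Schrödinger evolution.

## 1. Introduction

Linear response theory gives the conductivity of a disordered medium at a positive switching rate $\eta$. Bouclet, Germinet, Klein and Schenker [BGKS] derived this Kubo formula for ergodic Schrödinger operators, and computed its limit as $\eta\downarrow0$ for Fermi energies in a region of localization. Outside that region one expects that wave packets obey a heat equation, that the Kubo formula computes its diffusion coefficient, and that conduction requires extended states. The linear growth of the mean square displacement is the subject of the third problem in Simon's list [Si2].

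Diffusion is known in weak coupling limits [ESY, BDH], and for potentials that fluctuate in time [MS, Sc]. For a static potential with the uniform law, recent preprints report absolutely continuous spectrum at weak disorder when $d\ge3$ [O1], and pure point spectrum when $d=2$ [O2]. Building on estimates from [O1], Gao [G] proposes a proof of diffusion, in probability, for $d=3$, weak disorder and energies in one interval. These results on static diffusion all depend on a small parameter.

For reversible random walks in ergodic media, Kipnis and Varadhan [KV] (see also [DFGW]) obtained a Gaussian limit without any small parameter, leaving its nondegeneracy as a separate question. In this article we prove a theorem of that kind for the Schrödinger equation. We consider
$$H=H_0+W+\omega\quad\text{on }\ell^2(\mathbb Z^d),\qquad U(t)=e^{-itH},$$
where $H_0$ is the adjacency operator. The following is assumed throughout.

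**Assumption.** The $\omega_j$ are independent Cauchy variables of width $\gamma>0$, that is, with density $\gamma/(\pi(v^2+\gamma^2))$. The real field $W$ is stationary, ergodic and independent of $\omega$, and $\mathbb E|W_0|^a<\infty$ for some $a>0$.

The case $W=0$ is the Lloyd model [L]. Any of the usual Anderson models, perturbed by arbitrarily weak Cauchy noise, is also covered. We write $N(B)=\mathbb E\langle\delta_0,1_B(H)\delta_0\rangle$ for the density of states measure.

Our first result says that no moment grows faster than diffusively.

**Theorem 1.1.** *For every $q>0$ there is $C=C(d,\gamma,q)$ such that*
$$\mathbb E\sum_y|y|^q\,|U(t)_{y0}|^2\le C(1+t)^{q/2},\qquad t\ge0.$$

The main result is the following.

**Theorem 1.2.** *There is a nonrandom Borel function $D(E)$, with values in the real symmetric $d\times d$ matrices and $0\le D\le 8d/\gamma$, such that*
$$\lim_{t\to\infty}\mathbb E\sum_y e^{i\kappa\cdot y/\sqrt t}\,\big|(U(t)g(H)\delta_0)(y)\big|^2=\int|g(E)|^2e^{-\frac12\kappa\cdot D(E)\kappa}\,dN(E)\tag{1.1}$$
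*for all $\kappa\in\mathbb R^d$ and all bounded Borel functions $g$. For $g=1$ all moments of $y/\sqrt t$ converge. In particular,*
$$\lim_{t\to\infty}\frac1t\,\mathbb E\sum_y|y|^2|U(t)_{y0}|^2=\int\operatorname{tr}D(E)\,dN(E).$$

No time average is taken, and neighborhoods of mobility edges are not excluded. Next we relate $D$ to the spectral type.

**Theorem 1.3.** *There is a nonrandom Borel set $\mathcal S$ such that, almost surely, $1_{\mathcal S}(H)$ is the projection onto the absolutely continuous subspace of $H$. Moreover, $D(E)=0$ for $N$-a.e. $E\notin\mathcal S$.*

Thus the spectrum is purely absolutely continuous on $\{D\neq0\}$, and singular spectrum forces a mean square displacement $o(t)$. For general Schrödinger operators, pure point spectrum gives only $o(t^2)$ [Si1], and that exponent cannot be lowered [DJLS].

Finally, let $v_\alpha=i[H_0,y_\alpha]$ be the velocity and $\mathcal T$ the trace per unit volume. Up to the sign convention for the field, the Kubo formula of [BGKS] for the state $f(H)$ is
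$$\sigma_{\alpha\beta}(\eta;f)=\int_0^\infty e^{-\eta r}\,\mathcal T\big(v_\alpha\,U(r)\,i[y_\beta,f(H)]\,U(r)^*\big)\,dr .$$

**Theorem 1.4.** *If $f'$ is a Schwartz function, as for a Fermi–Dirac distribution at positive temperature, then*
$$\lim_{\eta\downarrow0}\sigma(\eta;f)=-\frac12\int f'(E)\,D(E)\,dN(E).$$

Let us outline the argument. For $t\ge0$ the propagator is analytic in each potential variable in the lower half-plane, so a Cauchy average is an evaluation at a complex point. This is Lloyd's observation [L]; a recent use of Cauchy potentials to construct martingales is in [Sa]. We use it to build stochastic integrals obeying an exact Itô isometry, although the potential is static. The displacement is, up to a bounded term, the antisymmetric part of such an integral. This is an analogue of the forward-backward decomposition of Lyons and Zheng [LZ], and a spatially localized version gives Theorem 1.1.

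By optimizing the part of the disorder used to build the integral, we then obtain a martingale approximation in the spirit of [KV]. Its quadratic variation is identified by rank one perturbation theory, following ideas of Jakšić and Last [JL]. A Lindeberg argument completes the proof.

We do not prove that $D$ is nonzero anywhere. The Cauchy component and the absence of a magnetic field are both essential to our method, so purely uniform or Gaussian potentials are not covered.

## 2. Anderson operators with a Cauchy component

### 2.1. Covariant operators and the trace per unit volume

We use the lattice version of the framework of [BGKS, Section 3]. The bounded covariant operators form a von Neumann algebra $\mathcal K_\infty$ with the normalized trace $\mathcal T(A)=\mathbb EA_{00}$. The norms $\|A\|_p=\mathcal T(|A|^p)^{1/p}$ satisfy Hölder's inequality. The space $\mathcal K_2$ is the Hilbert space of covariant matrices with inner product
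$$\langle A,B\rangle=\mathcal T(A^*B)=\mathbb E\langle A\delta_0,B\delta_0\rangle .$$
Transposition is an isometry of $\mathcal K_2$. Hence $\mathsf AB=\frac12(B-B^T)$ and $\mathsf SB=\frac12(B+B^T)$ define complementary orthogonal projections.

Fix a unit vector $e\in\mathbb R^d$, and let $x$ be multiplication by $x(y)=e\cdot y$. For $k\in\mathbb R$ set
$$\partial A=[x,A],\qquad A^k=e^{ikx}Ae^{-ikx}.$$
The map $A\mapsto A^k$ is multiplicative and preserves all the norms. On $\mathcal K_2$ it is a strongly continuous group with generator $i\partial$, and $\|\partial^nA\|_2^2=\mathbb E\sum_yx(y)^{2n}|A_{y0}|^2$.

### 2.2. Splittings and the propagator

Widths of independent Cauchy variables add. For $0<s\le\gamma$ we may therefore write
$$H=H_b+\xi,$$
where the $\xi_j$ are independent Cauchy variables of width $s$, and $H_b$ contains $W$ and an independent Cauchy field of width $\gamma-s$. We call this a *splitting of width $s$*. The enlarged probability space is ergodic, and almost surely all the potentials grow at most polynomially. We put
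$$Z=\xi+is,\qquad \bar Z=\xi-is,\qquad U_b(t)=e^{-itH_b},$$
and write $\mathbb E_j$ for the average over $\xi_j$ alone.

Call a random variable or vector $F$ *analytic* if, as a function of each $\xi_j$, it extends to a bounded continuous function on the closed lower half-plane that is holomorphic inside. The Poisson formula then gives
$$\mathbb E_jF=F|_{\xi_j=-is}.\tag{2.1}$$
For $t\ge0$ the vectors $U(t)\delta_l$ are analytic, since $U(t)$ is a contraction when $\operatorname{Im}\xi_j\le0$. Averaging over all the $\xi_j$ in the Dyson series gives Lloyd's formula
$$\mathbb E_\xi U(t)=e^{-s|t|}U_b(t).\tag{2.2}$$

Conjugation by $e^{a|\cdot-l|}$, with $0\le a\le1$, changes $H_0$ by an operator of norm at most $Ca$. Hence, for any real potential,
$$\|e^{a|\cdot-l|}U(t)e^{-a|\cdot-l|}\|\le e^{Ca|t|}.\tag{2.3}$$
For $t\ge0$ the same bound holds for the analytic continuations. Since $H$ is real, $U(t)^T=U(t)$.

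## 3. Stochastic integrals in a static potential

In this section a splitting is fixed.

### 3.1. The isometry

**Definition 3.1.** A measurable family of random vectors $c(r)=(c_j(r))_{j\in\mathbb Z^d}$, $r\in\mathbb R$, is *predictable* if:

1. each $c_j(r)$ is analytic and does not depend on $\xi_j$;
2. for some $a>0$ and every $t$ there is a nonrandom bound $|c_j(r)|\le C_te^{-a|j|+ar}$ for $r\le t$, valid also for the analytic continuations.

For any $c$ obeying the bound in 2, the integral
$$I_t(c)=i\int_{-\infty}^tU(t-r)\bar Zc(r)\,dr$$
converges almost surely. Both definitions apply to matrices column by column.

**Proposition 3.2.** *Let $c$ be predictable.*

*(i) We have*
$$\mathbb E\|I_t(c)\|^2=2s\int_{-\infty}^t\mathbb E\|c(r)\|^2dr.\tag{3.1}$$

*(ii) If $c(r)=0$ for $r<0$ and $\varphi$ is a bounded analytic vector, then $\mathbb E\langle I_t(c),U(t)\varphi\rangle=0$ for $t\ge0$.*

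*Both statements also hold with $H_0$ replaced by $0$.*

*Proof.* Write $I_t(c)=\sum_j\psi^j(t)$, where $\psi^j(t)=I_t(c_j\delta_j)$. Let $\mu_j$ be the spectral measure of $\delta_j$, and put $\hat c_j(E)=\int_{-\infty}^te^{irE}c_j(r)\,dr$. Then
$$\|\psi^j(t)\|^2=|Z_j|^2\int|\hat c_j|^2d\mu_j .$$
The density of $\xi_j$ is $s/(\pi|Z_j|^2)$. The spectral averaging formula $\int\mu_j(B)\,d\xi_j=|B|$ of [SW] and Plancherel's theorem give
$$\mathbb E_j\|\psi^j(t)\|^2=\frac s\pi\int|\hat c_j(E)|^2dE=2s\int_{-\infty}^t|c_j(r)|^2dr.\tag{3.2}$$

It remains to prove orthogonality relations. By (3.2) we may cut off and mollify in time. We thus assume that each $c_j$ is smooth and compactly supported in $(-\infty,t)$, or in $(0,t)$ for (ii).

Suppose that $\psi(r)$ is bounded and analytic as a function of $\xi_j$, and that $i\psi_j'=(H\psi)_j$ near the support of $c_j$. Integration by parts gives
$$\Phi_j(\psi):=Z_j\int\bar c_j(r)\psi_j(r)\,dr=-\int\Big(i\bar c_j'\,\psi_j+\bar c_j\big((H_b-is)\psi\big)_j\Big)dr .$$
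The right side is a bounded analytic function of $\xi_j$, because $c_j$ does not depend on $\xi_j$. The left side vanishes at $\xi_j=-is$. By (2.1),
$$\mathbb E_j\Phi_j(\psi)=0 .$$

For $l\ne j$ this applies to $\psi=\psi^l$. Differentiating the inner product in time gives
$$\langle\psi^j(t),\psi^l(t)\rangle=-i\Phi_j(\psi^l)+i\,\overline{\Phi_l(\psi^j)} .$$
For fixed $H_b$, both terms are integrable in $\xi$, by the formula for $\Phi_j$ and (3.2). So the $\psi^j(t)$ are orthogonal in mean square, and (i) follows.

For (ii), take $\psi(r)=U(r)\varphi$ and note that $\langle\psi^j(t),U(t)\varphi\rangle=-i\Phi_j(\psi)$. ∎

### 3.2. Decomposition of the displacement

Let $\chi:\mathbb Z^d\to\mathbb R$ be a nonrandom Lipschitz function. Put $J=i[H_0,\chi]$ and, for $t\ge0$,
$$Y(t)=[\chi,U(t)]=\int_0^tU(t-r)JU(r)\,dr .$$
For $r\in\mathbb R$ define
$$b(r)=\int_{\max(r,0)}^\infty e^{-s(u-r)}\,U_b(r-u)\,J\,U(u)\,du,\qquad c(r)_{jl}=\mathbb E_j\,b(r)_{jl}.\tag{3.3}$$
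The entries of $b(r)$ are analytic, since $u\ge0$ and $U_b$ does not depend on $\xi$. By (2.3) with small $a$, the columns of $b$ obey the bound in Definition 3.1. Hence the columns of $c$ are predictable. We set $M(t)=I_t(c)$.

**Proposition 3.3.** *For $t\ge0$, almost surely,*
$$Y(t)=\mathsf A\big(M(t)-b(t)\big).\tag{3.4}$$

*Proof.* Put $Y(r)=0$ for $r<0$. Since $H_b+is=H-\bar Z$,
$$b'=-iHb+i\bar Zb-1_{r>0}JU(r),\qquad Y'=-iHY+1_{r>0}JU(r).$$
These identities hold on columns, which lie in the domains of the potentials because they decay exponentially. Adding them and integrating from $-\infty$, we get
$$Y(t)+b(t)=I_t(b)=M(t)+I_t(b-c).$$
The matrix $Y(t)$ is antisymmetric, so it suffices to show that $I_t(b-c)$ is symmetric.

Let $U^{[j]}(u)=\mathbb E_jU(u)$, the propagator with $\xi_j$ replaced by $-is$. Duhamel's formula reads
$$U(u)-U^{[j]}(u)=-iZ_j\int_0^uU^{[j]}(u-v)\,|\delta_j\rangle\langle\delta_j|\,U(v)\,dv .$$
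Inserting this in (3.3) and substituting $u\mapsto u+v$ gives
$$(b-c)(r)_{jl}=-iZ_j\int_0^\infty F_j(r-v)\,U(v)_{jl}\,dv,$$
where
$$F_j(w)=\int_{\max(w,0)}^\infty e^{-s(u-w)}\big(U_b(w-u)JU^{[j]}(u)\big)_{jj}\,du=O\big(e^{s\min(w,0)}\big).$$
Therefore
$$I_t(b-c)_{yl}=\sum_j|Z_j|^2\int_0^\infty\!\!\int_0^\infty U(v')_{yj}\,F_j(t-v'-v)\,U(v)_{jl}\,dv\,dv' .$$
Each summand is symmetric in $y$ and $l$, because $U(v)^T=U(v)$. ∎

## 4. Diffusive bounds and the diffusion matrix

### 4.1. All moments

The idea is to let $\chi$ vary only in a slab far from both endpoints of a path. Reaching the slab is then already unlikely from either end, which makes the resulting estimate self-improving.

*Proof of Theorem 1.1.* Take $s=\gamma$, and set
$$Q_t(R)=\mathbb E\sum_{|y_1|\ge R}|U(t)_{y0}|^2 .$$
For an integer $R\ge1$, apply Proposition 3.3 with $\chi(y)=\max(-R,\min(R,y_1))$. Then $\|J\|\le2$ and $J=J1_{\{|y_1|\le R\}}$. Write $B=M(t)-b(t)$. For $y_1\ge2R$ and $l_1\le-2R$, (3.4) gives
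$$8R^2|U(t)_{yl}|^2\le|B_{yl}|^2+|B_{ly}|^2 .$$

Take expectations, and sum over $y_1\ge2R$ and over $l=ne_1$ with $n\le-2R$. The function $y\mapsto\mathbb E|U(t)_{y0}|^2$ is even, by symmetry and covariance. So the terms with $-3R\le n\le-2R$ already contribute at least $4R^3Q_t(5R)$ on the left. On the right we use invariance under translations orthogonal to $e_1$. This yields
$$4R^3Q_t(5R)\le\sum_{|n|\ge2R}\mathbb E\|B\delta_{ne_1}\|^2 .\tag{4.1}$$

By the Cauchy–Schwarz inequality,
$$\|b(r)\delta_l\|^2\le\frac1s\int_{\max(r,0)}^\infty e^{-s(u-r)}\|JU(u)\delta_l\|^2du .$$
Also $\mathbb E\|c(r)\delta_l\|^2\le\mathbb E\|b(r)\delta_l\|^2$ by Jensen's inequality. Thus (3.1) gives
$$\mathbb E\|B\delta_l\|^2\le\frac6s\int_0^\infty e^{-s(u-t)_+}\,\mathbb E\|JU(u)\delta_l\|^2du .$$
Every source in (4.1) is at distance at least $R$ from the slab, so
$$\sum_{|n|\ge2R}\mathbb E\|JU(u)\delta_{ne_1}\|^2\le4(2R+1)\,Q_u(R).$$
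Combining these estimates,
$$Q_t(5R)\le\frac{18}{\gamma R^2}\int_0^\infty e^{-\gamma(u-t)_+}Q_u(R)\,du .$$
Starting from $Q\le1$, induction gives $Q_t(R)\le C_n\big((1+t)/R^2\big)^n$ for every $n$. The same holds for each coordinate, and the theorem follows. ∎

For $t\le1$ and $n\ge1$, Duhamel's formula and (2.3) give $\|\partial^nU(t)\|_2\le C_nt$. Hence
$$\|\partial U(t)\|_2\le Ct^{1/2},\quad\|\partial^2U(t)\|_2\le Ct\quad(t\ge0),\qquad\|\partial^3U(t)\|_2\le Ct^{3/2}\quad(t\ge1).\tag{4.2}$$
The constants are uniform when $\gamma$ is replaced by any width in $[\gamma/2,\gamma]$.

### 4.2. The martingale approximation

From now on $\chi=x$. Then $J$, $Y(t)=\partial U(t)$, $b$, $c$ and $M$ are covariant. Put $m(t)=\|Y(t)\|_2^2$, and note that
$$Y(t+h)=Y(h)U(t)+U(h)Y(t).\tag{4.3}$$
With $\mathcal X=b(0)$ we have $b(r)=\mathcal XU(r)$ for $r\ge0$, and $b(r)=e^{sr}U_b(r)\mathcal X$ for $r\le0$. Define
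$$\Gamma=2s\,\mathcal X^*\mathcal X .$$
Since $\|\mathcal X\|_\infty\le\|J\|/s\le2\sqrt d/s$, we have $0\le\Gamma\le8d/s$.

**Lemma 4.1.** *Let $m_b(t)=\|\partial U_b(t)\|_2^2$. Then*
$$\mathcal T(\Gamma)=4s^2\int_0^\infty e^{-2st}m_b(t)\,dt,\tag{4.4}$$
*and*
$$m(t)+\|M(t)-Y(t)\|_2^2+2s\int_0^t\|b(r)-c(r)\|_2^2\,dr\le t\,\mathcal T(\Gamma)+C_s(1+\sqrt t).\tag{4.5}$$
*The constant $C_s$ is bounded when $s$ is bounded away from zero.*

*Proof.* Let $K(w)=\mathcal T\big(U_b(-w)JU_b(w)J\big)$. By (2.2),
$$\mathcal T(\mathcal X\mathcal X^*)=\int_0^\infty\!\!\int_0^\infty e^{-s(u+v)-s|u-v|}K(u-v)\,du\,dv=\frac1{2s}\int_{\mathbb R}e^{-2s|w|}K(w)\,dw .$$
Since $m_b(t)=\int_{-t}^t(t-|w|)K(w)\,dw$, this is (4.4).

The map $b(r)\mapsto c(r)$ is an orthogonal projection in $\mathcal K_2$. By (3.1),
$$\|M(t)\|_2^2+2s\int_0^t\|b-c\|_2^2\,dr\le t\,\mathcal T(\Gamma)+\|\mathcal X\|_2^2 .$$
By (3.4), $Y=\mathsf AM-\mathsf Ab$ and $M-Y=\mathsf SM+\mathsf Ab$. Now use $\|\mathsf AM\|_2^2+\|\mathsf SM\|_2^2=\|M\|_2^2$ and $\|b(t)\|_2=\|\mathcal X\|_2$. ∎

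**Proposition 4.2.** *The limit $\Delta=\lim_{t\to\infty}m(t)/t$ exists. It equals the infimum of $\mathcal T(\Gamma)$ over all splittings.*

*Proof.* Let $H_\rho$ be the model with Cauchy width $\gamma-\rho$, and define $U_\rho$ and $m_\rho$ accordingly. Put
$$A(\rho,s)=4s^2\int_0^\infty e^{-2st}m_\rho(t)\,dt,\qquad\Delta=\inf_{0<s\le\gamma}A(s,s).$$
By (4.4), $\Delta$ is the infimum in the statement. Consider the functions
$$f_\rho(a)=\rho\,m_\rho(a/\rho),\qquad 0<\rho\le\gamma/2 .$$
By (4.2) and (4.3), $f_\rho(a)\le Ca$ and the functions $\sqrt{f_\rho}$ are equicontinuous. Let $f$ be a locally uniform limit point as $\rho\downarrow0$.

For $\rho<s$, the operator $H_\rho$ has a splitting of width $s-\rho$ with $H_b=H_s$. So (4.5) gives
$$f_\rho(a)\le aA(s,s-\rho)+o(1)\qquad(\rho\downarrow0).$$
As $s$ is arbitrary, $f(a)\le a\Delta$. On the other hand,
$$\int_0^\infty4e^{-2a}f_\rho(a)\,da=A(\rho,\rho)\ge\Delta=\int_0^\infty4e^{-2a}\,a\Delta\,da .$$
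Hence $f(a)=a\Delta$. We conclude that $f_\rho(a)\to a\Delta$ for every $a$.

To return to $H$, realize it as $H_\rho$ plus a Cauchy field of width $\rho$. By (2.2),
$$\|U(t)-U_\rho(t)\|_2^2=2-2e^{-\rho t}\le2\rho t .$$
With $\rho=a/t$, the fourth moment bound in (4.2) gives
$$|m(t)-m_\rho(t)|\le\|U(t)-U_\rho(t)\|_2\big(\|\partial^2U(t)\|_2+\|\partial^2U_\rho(t)\|_2\big)\le C\sqrt a\,t .$$
Since $m_\rho(t)/t=f_\rho(a)/a$, we get $\limsup_t|m(t)/t-\Delta|\le C\sqrt a$. Let $a\downarrow0$. ∎

We call $\varepsilon=\mathcal T(\Gamma)-\Delta$ the *excess* of the splitting. It can be made arbitrarily small. From (4.5) we obtain the martingale approximation
$$\sup_{0\le r\le t}\|M(r)-Y(r)\|_2^2\le\varepsilon t+o(t),\qquad2s\int_0^t\|b-c\|_2^2\,dr\le\varepsilon t+o(t).\tag{4.6}$$

### 4.3. Resolving the energy

Define positive measures on $\mathbb R$ by
$$\lambda_t(B)=t^{-1}\|Y(t)1_B(H)\|_2^2,\qquad\lambda^\Gamma(B)=\mathcal T\big(1_B(H)\Gamma\big).$$

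**Proposition 4.3.** *As $t\to\infty$, the measures $\lambda_t$ converge weakly to a measure $\lambda$ of mass $\Delta$. For every splitting, $\lambda\le\lambda^\Gamma$.*

*Proof.* Let $g(E)=\sum_{n=0}^pg_ne^{-inhE}$ with $h>0$. By (4.3) and (3.4), with errors bounded in $\mathcal K_2$,
$$Y(t)g(H)=\sum_ng_nY(t+nh)+O(1)=\mathsf A\,I_t\Big(\sum_ng_nc(\cdot+nh)\Big)+O(1).$$
For $r\ge0$ the integrand is an orthogonal projection of $\mathcal XU(r)g(H)$. So (3.1) gives
$$\limsup_{t\to\infty}\int w\,d\lambda_t\le\int w\,d\lambda^\Gamma\tag{4.7}$$
for $w=|g|^2$. By the Fejér–Riesz theorem, this covers every nonnegative periodic trigonometric polynomial.

Now let $w$ be a real periodic trigonometric polynomial with $|w|\le1$. Applying (4.7) to $1\pm w$ and using $\lambda_t(\mathbb R)\to\Delta$, we get
$$\limsup_{t\to\infty}\Big|\int w\,d\lambda_t-\int w\,d\lambda^\Gamma\Big|\le\varepsilon .$$
These functions $w$ determine the total variation norm. So two splittings satisfy $\|\lambda^\Gamma-\lambda^{\Gamma'}\|\le\varepsilon+\varepsilon'$, and $\lambda^\Gamma$ converges in norm to a measure $\lambda$ as $\varepsilon\to0$.

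The Fourier transforms of $\lambda_t$ then converge to that of $\lambda$, which gives weak convergence. The inequality $\lambda\le\lambda^\Gamma$ follows from (4.7). ∎

The splitting $s=\gamma$ gives $\lambda\le(8d/\gamma)N$. Put $D_e=d\lambda/dN$. Since $Y(t)$ is linear in $e$, polarization yields a real symmetric matrix function $D$ with
$$D_e(E)=e\cdot D(E)e,\qquad0\le D\le8d/\gamma .$$
This is the function that appears in our theorems.

## 5. Spectral type and time averages

### 5.1. Rank one perturbations

Let $G_{jl}(z)=\langle\delta_j,(H-z)^{-1}\delta_l\rangle$. Let $P_{\rm ac}$ and $P_{\rm s}$ be the projections onto the absolutely continuous and singular subspaces of $H$. The next lemma is essentially due to Jakšić and Last [JL]; we include the argument.

**Lemma 5.1.** *There is a nonrandom Borel set $\mathcal S$ such that, almost surely:*

*(i) for a.e. $E\in\mathcal S$ all the numbers $\operatorname{Im}G_{jl}(E+i0)$ are nonzero, and for a.e. $E\notin\mathcal S$ they all vanish;*

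*(ii) $P_{\rm ac}=1_{\mathcal S}(H)$;*

*(iii) if $H'$ is obtained by resampling $\xi_0$, there is a Borel set $B$ with $1_B(H)=P_{\rm s}$ and $1_B(H')=0$.*

*Proof.* By the resolvent identity,
$$G_{jj}=\frac1{\xi_j-\Sigma_j},\qquad G_{lj}=g_{lj}G_{jj},$$
where $\Sigma_j$ and $g_{lj}$ do not depend on $\xi_j$. The function $g_{lj}$ is in the Nevanlinna class. It is not identically zero, since $(H^n)_{lj}\neq0$ for $n=|l-j|_1$. So its boundary values are finite and nonzero a.e.

For a.e. $E$ at which $\Sigma_j(E+i0)$ is not real, $\operatorname{Im}G_{lj}(E+i0)$ vanishes for at most one value of $\xi_j$. Also $|\operatorname{Im}G_{lj}|^2\le\operatorname{Im}G_{ll}\operatorname{Im}G_{jj}$. By Fubini's theorem, the sets $\{E:\operatorname{Im}G_{jj}(E+i0)>0\}$ almost surely agree for all $j$, up to null sets. By ergodicity they agree with a nonrandom set $\mathcal S$. This proves (i).

The singular part $\mu_j^{\rm s}$ is carried by the Lebesgue null set
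$$B_j=\{E:\Sigma_j(E+i0)=\xi_j\}.$$
By spectral averaging, $\mu_j$ almost surely gives no weight to a null set that does not depend on $\xi_j$. Applied to $\{E\in\mathcal S:\Sigma_j(E+i0)\in\mathbb R\}$, this gives $\mu_j^{\rm s}(\mathcal S)=0$, and hence (ii).

Let $\mu_{lj}$ be the off-diagonal spectral measure. Poltoratski's theorem [P] states that the ratio of Borel transforms $g_{lj}(E+i0)$ equals $d\mu_{lj}/d\mu_j$ for $\mu_j^{\rm s}$-a.e. $E$. By spectral averaging again, this ratio is almost surely nonzero $\mu_j^{\rm s}$-a.e. Since $\mu_{lj}\ll\mu_l$, we get $\mu_j^{\rm s}\ll\mu_l$. So $B=B_0$ carries every $\mu_j^{\rm s}$. The corresponding set for $H'$ is disjoint from $B$, which proves (iii). ∎

### 5.2. The singular spectrum does not conduct

*Proof of Theorem 1.3.* Fix a splitting with excess $\varepsilon$, and let $\varphi=\mathcal X^T\delta_0$. For $r\ge0$, row $0$ of $c(r)$ is the vector $\mathbb E_0[U(r)\varphi]$. We decompose $\varphi=P_{\rm ac}\varphi+P_{\rm s}\varphi$. By Jensen's inequality,
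$$\mathbb E\big\|\mathbb E_0[U(r)P_{\rm ac}\varphi]\big\|^2\le\|\mathcal XP_{\rm ac}\|_2^2 .$$
With primes denoting a resampling of $\xi_0$,
$$\mathbb E\big\|\mathbb E_0[U(r)P_{\rm s}\varphi]\big\|^2=\mathbb E\,\langle P_{\rm s}\varphi,\,U(r)^*U'(r)P'_{\rm s}\varphi'\rangle .$$

Any weak limit point of $t^{-1}\int_0^tU(r)^*U'(r)\,dr$ intertwines the two unitary groups, and hence their spectral projections. By Lemma 5.1(iii) its range is orthogonal to that of $P_{\rm s}$. So the last display tends to zero in Cesàro mean, by dominated convergence.

Using (3.4) and (3.1), we conclude that
$$\Delta\le\limsup_{t\to\infty}\frac{2s}t\int_0^t\|c(r)\|_2^2\,dr\le\mathcal T(P_{\rm ac}\Gamma).$$
Thus $\lambda(\mathcal S^c)\le\lambda^\Gamma(\mathcal S^c)=\mathcal T(P_{\rm s}\Gamma)\le\varepsilon$. Since $\varepsilon$ can be made arbitrarily small and $e$ is arbitrary, the theorem follows. ∎

### 5.3. The time average of the quadratic variation

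**Proposition 5.2.** *Let $\Gamma_L=L^{-1}\int_0^LU(r)^*\Gamma U(r)\,dr$, for a splitting with excess $\varepsilon$. Then*
$$\lim_{L\to\infty}\|\Gamma_L-D_e(H)\|_1=\varepsilon .$$

*Proof.* By the mean ergodic theorem, $\Gamma_L$ converges in $\mathcal K_2$ to the same limit $\bar\Gamma$ as $L\to+\infty$ and as $L\to-\infty$. This limit is bounded and nonnegative, and it commutes with $H$. Along a subsequence the convergence is almost surely strong. We claim that
$$\bar\Gamma P_{\rm ac}=h(H)P_{\rm ac}\quad\text{for a nonrandom function }h.\tag{5.1}$$

Let primes denote a resampling of $\xi_j$, and put $u=\xi_j'-\xi_j\ne0$. Let $\mathcal H_j$ be the absolutely continuous part of the cyclic subspace of $\delta_j$. We use two facts on rank one scattering [Y].

- The wave operators $\Omega_\pm=\operatorname{s-lim}_{r\to\pm\infty}U'(r)^*U(r)P_{\rm ac}$ exist and are complete.
- On $\mathcal H_j$, the operator $S=\Omega_+^*\Omega_-$ is multiplication by $(1+uG_{jj}(E-i0))/(1+uG_{jj}(E+i0))$, which differs from $1$ a.e. on $\mathcal S$. On $\operatorname{Ran}P_{\rm ac}\ominus\mathcal H_j$ it is the identity.

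The operator $\Gamma'-\Gamma$ is compact, by Duhamel's formula. Hence, for $\varphi,\psi\in\operatorname{Ran}P_{\rm ac}$,
$$\langle U'(r)\Omega_\pm\varphi,\Gamma'U'(r)\Omega_\pm\psi\rangle-\langle U(r)\varphi,\Gamma U(r)\psi\rangle\to0\qquad(r\to\pm\infty).$$
Averaging in $r$ gives $\Omega_\pm^*\bar\Gamma'\Omega_\pm=\bar\Gamma P_{\rm ac}$ for both signs. So $\bar\Gamma$ commutes with $S$, and therefore preserves $\mathcal H_j$. By cyclicity,
$$\bar\Gamma P_{\rm ac}\delta_j=h_j(H)P_{\rm ac}\delta_j$$
for a real function $h_j$. As a Radon–Nikodym derivative, $h_j$ can be chosen jointly measurable in the energy and the disorder.

Computing $\langle\delta_l,g(H)\bar\Gamma P_{\rm ac}\delta_j\rangle$ in two ways, for arbitrary $g$, gives
$$(h_j-h_l)(E)\operatorname{Im}G_{lj}(E+i0)=0\quad\text{for a.e. }E .$$
By Lemma 5.1(i), $h_j=h_l$ a.e. on $\mathcal S$. This common function is translation invariant, hence nonrandom, which proves (5.1).

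Since $\mathcal T(1_B(H)\bar\Gamma)=\lambda^\Gamma(B)$, we have $h=d\lambda^\Gamma/dN\ge D_e$ on $\mathcal S$. Off $\mathcal S$, $D_e=0$ by Theorem 1.3. Thus $\bar\Gamma-D_e(H)$ is nonnegative, and its trace is $\mathcal T(\Gamma)-\Delta=\varepsilon$. ∎

## 6. Central limit theorem and Kubo formula

### 6.1. Locality of the stochastic integral

We need to move a slowly varying phase through the integral $I_h$.

**Lemma 6.1.** *Let $c$ be covariant, predictable and supported in $[0,h]$, with $2s\|c(r)\|_2^2\le1$. If $k^2h\le1$, then*
$$\|I_h(c)^k-I_h(c^k)\|_1\le C\sqrt h\,(k^2h)^{1/7},$$
*with $C$ independent of the splitting.*

*Proof.* Adjoin to the probability space a uniform angle $\theta$, which the translation by $y$ shifts by $kx(y)$. Then $\alpha=e^{i(kx+\theta)}$ is a covariant unitary, and
$$I_h(c)^k-I_h(c^k)=\big(\alpha I_h(c)-I_h(\alpha c)\big)\alpha^* .$$

Fix an arc of the unit circle. Let $P$ project onto the sites where $\alpha$ lies in the arc. Let $F_w$ project onto the sites where the angular distance from $\alpha$ to the arc exceeds $w$. Define
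$$\beta(h,w)=\sup_c\|F_wI_h(Pc)\|_1,$$
where the supremum is over all $c$ as in the statement.

For $0\le w'<w$, Chebyshev's inequality and (4.2) give
$$\|F_wU(h/2)(1-F_{w'})\|_2\le\frac{Ck^2h}{(w-w')^2}.$$
Split the integral at time $h/2$, and insert $F_{w'}+(1-F_{w'})$ after its first half. Hölder's inequality and (3.1) give
$$\beta(h,w)\le2\beta(h/2,w')+\frac{Ck^2h^{3/2}}{(w-w')^2}.\tag{6.1}$$

Let $I^0$ be the integral with $H_0$ replaced by $0$. Then $F_wI_h^0(Pc)=0$, and
$$I_h(Pc)=I_h^0(Pc)-i\int_0^hU(h-r)H_0I_r^0(Pc)\,dr .$$
By (3.1), $\beta(h,w)\le Ch^{3/2}$ for all $w\ge0$.

Now iterate (6.1), with times $2^{-n}h$ and distances $2^{-n/8}w$. By the last bound, the remainder after $n$ steps is $O(2^{-n/2})$. Hence
$$\beta(h,w)\le\frac{Ck^2h^{3/2}}{w^2}\sum_{n\ge0}2^{\,n-3n/2+n/4}\le\frac{Ck^2h^{3/2}}{w^2}.$$

Divide the circle into $p$ equal arcs, with projections $P_n$ and midpoints $\alpha_n$. Then
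$$\alpha I_h(c)-I_h(\alpha c)=\sum_n(\alpha-\alpha_n)I_h(P_nc)-I_h\Big(\sum_n(\alpha-\alpha_n)P_nc\Big).$$
By (3.1), the last term has norm at most $C\sqrt h/p$, and $\sum_n\|I_h(P_nc)\|_2\le\sqrt{ph}$. In the first sum, $|\alpha-\alpha_n|\le C/p$ within distance $1/p$ of the $n$-th arc, and the remaining part of each term is bounded by $2\beta(h,1/p)$. The total is at most
$$C\sqrt h\,\big(p^{-1/2}+p^3k^2h\big).$$
Take $p=\lceil(k^2h)^{-2/7}\rceil$. ∎

### 6.2. The heat equation

For bounded Borel $g$ put
$$\nu_{t,k}(g)=\mathcal T\big(g(H)U(t)^*U(t)^k\big).$$
By Hölder's inequality, $|\nu_{t,k}(g)|\le\|g\|_{L^1(N)}$.

**Proposition 6.2.** *If $t\to\infty$ with $k^2t$ bounded, then*
$$\nu_{t,k}(g)-\int g\,dN+\frac{k^2}2\int_0^t\nu_{r,k}(gD_e)\,dr\to0.\tag{6.2}$$

*Proof.* Trigonometric polynomials are dense in $L^1(N)$, and $D_e$ is bounded. So we may take $g(E)=e^{i(a_1-a_2)E}$ with $a_1,a_2\ge0$. For $B\in\mathcal K_\infty$ set
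$$\phi_B(r)=\langle U(r+a_1),\,B\,U(r+a_2)^k\rangle .$$
Then $|\phi_B|\le\|B\|_1$, and $\phi_{w(H)}(r)=\nu_{r,k}(gw)+o(1)$ uniformly in $r$, for bounded $w$.

Fix a large integer $K$ and a splitting with excess $\varepsilon\le1$. Put
$$h=t/K,\qquad\rho=\sup_{0\le r\le t+a_1+a_2}\|M(r)-Y(r)\|_2 .$$
By (4.6), $\rho^2\le\varepsilon t+o(t)$. Below, the constants in $O(\cdot)$ do not depend on $K$ or on the splitting.

*Step 1: expansion over one block.* Write $Y=Y(h)$ and $X=U(h)^*Y$. Then $X=X^*$, and $U(h)^*\partial^2U(h)=\partial X+Y^*Y$. Taylor's formula and (4.2) give, with a remainder measured in $\|\cdot\|_1$,
$$U(h)^*U(h)^k=1+\frac{ik}2(X+X^k)-\frac{k^2}2Y^*Y^k+O(|k|^3h^{3/2}).$$
For $0\le r\le t-h$ put $A_n=U(r+a_n)$, $n=1,2$. Then
$$\begin{aligned}\phi_1(r+h)-\phi_1(r)={}&\frac{ik}2\Big(\langle YA_1,U(h)A_2^k\rangle+\langle U(h)A_1^{-k},YA_2\rangle\Big)\\&-\frac{k^2}2\langle YA_1,(YA_2)^k\rangle+O(|k|^3h^{3/2}).\end{aligned}\tag{6.3}$$
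Let $c_n(v)=1_{[0,h]}(v)\,c(r+a_n+v)$. Then $I_h(c_n)=M(r+a_n+h)-U(h)M(r+a_n)$, so by (4.3)
$$\|YA_n-I_h(c_n)\|_2\le2\rho.\tag{6.4}$$

*Step 2: the linear terms.* The vectors $A_n^{\pm k}\delta_0$ are bounded and analytic. By (6.4) and Proposition 3.2(ii), the terms linear in $k$ in (6.3) are $O(|k|\rho)$.

*Step 3: the quadratic term.* We have $2s\|c_n(v)\|_2^2\le\mathcal T(\Gamma)\le\Delta+1$. Set
$$R=I_h(c_2)^k-I_h(c_2^k),\qquad\delta=(k^2h)^{1/7}.$$
By (3.1) and Lemma 6.1, $\|R\|_2\le C\sqrt h$ and $\|R\|_1\le C\delta\sqrt h$.

For $q>0$, (4.2) shows that $Y$ is within $Cqh$, in $\mathcal K_2$, of the operator $(U(h)^q-U(h))/(iq)$, whose norm is at most $2/q$. Taking $q=\sqrt{\delta/h}$ gives
$$|\langle YA_1,R\rangle|\le C\big(\delta\sqrt h/q+qh^{3/2}\big)\le C\sqrt\delta\,h .$$
Using (6.4) twice, and then the polarized form of (3.1), we obtain
$$\langle YA_1,(YA_2)^k\rangle=2s\int_0^h\langle c_1(v),c_2(v)^k\rangle\,dv+O\big(\rho\sqrt h+\sqrt\delta\,h\big).$$

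*Step 4: summation.* Sum (6.3) over the $K$ blocks. By (4.6), replacing $c$ by $b$ in the resulting integral costs $O(\sqrt\varepsilon)+o(1)$. Since $b(r)=\mathcal XU(r)$ and $\|\mathcal X^k-\mathcal X\|_2\to0$, we find
$$\phi_1(t)-\phi_1(0)+\frac{k^2}2\int_0^t\phi_\Gamma(r)\,dr=O\big(K\sqrt\varepsilon+K^{-1/14}\big)+o(1).$$

For $v$ in a bounded interval, $\phi_\Gamma(r+v)=\phi_{U(v)^*\Gamma U(v)}(r)+o(1)$, uniformly in $r$. So for fixed $L$ we may replace $\Gamma$ by $\Gamma_L$ at a cost $o(1)$. By Proposition 5.2, with $L$ large, we may then replace $\Gamma_L$ by $D_e(H)$ at a cost $O(\varepsilon+K^{-1})$.

The upper limit of the absolute value of the expression in (6.2) is therefore at most $C(K\sqrt\varepsilon+K^{-1/14})$. Let $\varepsilon\to0$, and then $K\to\infty$. ∎

*Proof of Theorem 1.2.* Write $\kappa=|\kappa|e$, and let $k=|\kappa|/\sqrt T$, where $T\to\infty$ along any sequence. For $0\le u\le1$ put
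$$\Theta(u,g)=\limsup_T\Big|\nu_{uT,k}(g)-\int g\,e^{-u|\kappa|^2D_e/2}\,dN\Big|\le2\|g\|_\infty .$$
Proposition 6.2 and Fatou's lemma give
$$\Theta(u,g)\le\frac{|\kappa|^2}2\int_0^u\Theta(v,gD_e)\,dv .$$
Iterating, $\Theta(u,g)\le2\|g\|_\infty(|\kappa|^2\|D_e\|_\infty/2)^n/n!$ for every $n$. Hence $\Theta=0$.

At time $T$, the left side of (1.1) is $\langle U(T)g(H),U(T)^kg(H)^k\rangle$. This equals $\nu_{T,k}(|g|^2)+o(1)$, because $g(H)^k\to g(H)$ in $\mathcal K_2$. This proves (1.1). Convergence of moments follows from Lévy's continuity theorem and the uniform integrability supplied by Theorem 1.1. ∎

### 6.3. The Einstein relation

*Proof of Theorem 1.4.* Consider the current-current correlation measures
$$\mathfrak m_{\alpha\beta}(B\times B')=\mathcal T\big(1_B(H)v_\alpha1_{B'}(H)v_\beta\big).$$
They are finite. By transposition and cyclicity of the trace, they are symmetric in $\alpha,\beta$ and in the two energies.

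In the joint spectral representation of left and right multiplication by $H$ on $\mathcal K_2$, the operator $i[y_\beta,f(H)]$ is $v_\beta$ multiplied by $-(f(E)-f(E'))/(E-E')$. This follows from Duhamel's formula and the Fourier representation of $f'$. Hence $\sigma(\eta;f)$ is symmetric, and with the positive measure $\mathfrak m_e=\sum e_\alpha e_\beta\mathfrak m_{\alpha\beta}$,
$$e\cdot\sigma(\eta;f)e=-\frac12\iint\frac{f(E)-f(E')}{E-E'}\,d\pi_\eta,\qquad d\pi_\eta=\frac{2\eta\,d\mathfrak m_e}{\eta^2+(E-E')^2}.$$

For bounded continuous $g$, the same representation gives
$$\iint g(E')\,d\pi_\eta=\eta^2\int_0^\infty te^{-\eta t}\Big(\int g\,d\lambda_t\Big)dt .$$
By Proposition 4.3, this tends to $\int gD_e\,dN$ as $\eta\downarrow0$. For every $\delta>0$, the mass of $\pi_\eta$ on $\{|E-E'|>\delta\}$ tends to zero. Since $f'$ is bounded and uniformly continuous, the difference quotient may be replaced by $f'(E')$ in the limit. As $e$ is arbitrary, the theorem follows. ∎
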